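# Simultaneous Inference of Treatment Effects in Master Protocol Trials with Many Arms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Qian et al. (2024) proved that six estimators of the treatment effect in the entire concurrently eligible (ECE) population are asymptotically normal, for one fixed pair of arms in a trial with a fixed number of arms. We extend their theorem to all comparisons at once, with arbitrary eligibility patterns and a growing number $J$ of arms. Let $m$ be the smallest effective arm size. For bounded outcomes and comparisons that are not nearly collinear, the joint normal approximation holds when $(\log J)^3=o(m)$, and this condition cannot be weakened. With no restriction on the correlations, an additional factor $(\log\log J)^2$ suffices. A sign-flip bootstrap gives simultaneous intervals with asymptotically exact coverage. The main tool is a new central limit theorem for sums of bounded vectors with arbitrary covariance. It lowers the exponent of the logarithm of the dimension from five to the optimal value three.

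## 1 Introduction

### 1.1 Background

A master protocol studies many interventions, each with its own eligibility criteria and enrollment period. Qian et al. (2024) define the effect of arm $j$ versus arm $k$ on the ECE population, which consists of the individuals who could have been randomized to either arm. Their Theorem 1 gives bivariate normal limits for six estimators: inverse probability weighting (IPW), its stabilized and augmented versions (SIPW, AIPW, SAIPW), post-stratification (PS), and adjusted post-stratification (APS).

That theorem fixes the pair $(j,k)$ and the design. A long-running protocol, however, accumulates arms while each arm stays modest in size. Selecting the best arm or controlling the familywise error requires the joint law of many estimates, each defined on its own population.

### 1.2 Two questions

*1. For how many arms does the normal approximation hold jointly?*

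Theorem 1 below covers all six estimators. For the designs of Corollary 1 it requires only $(\log J)^3=o(m)$. Under equal allocation among $n$ participants, this reads $J(\log J)^3=o(n)$. Theorem 2 shows that $o$ cannot be replaced by $O$.

*2. Does the answer depend on how the comparisons overlap?*

Shared arms and nested populations make the covariance matrix singular or nearly so. We show that this costs at most a factor $(\log\log J)^2$. It costs nothing if pairwise correlations stay away from $\pm1$, even when the matrix is singular.

### 1.3 Prior work

The ECE framework has been carried over to re-enrollment (Wan et al., 2026) and nonconcurrent data (Qian et al., 2026). Bofill Roig et al. (2026) discuss estimands under time trends. For flexible working models, Bannick et al. (2025) treat cross-fitting, and Qiu (2025) bounds the coverage error of a single interval. To our knowledge, none of these works lets the number of comparisons grow.

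The relevant probability theory concerns a sum of $n$ vectors in $\mathbb R^p$, approximated uniformly over rectangles. For arbitrary covariance, Chernozhukov, Chetverikov and Kato (2017) required $\log^7(pn)=o(n)$ and conjectured that the right exponent is three. The best exponent known to us is five, due to Chernozhukov, Chetverikov, Kato and Koike (2022); see Deng and Zhang (2020) for the bootstrap. In our problem, that result would require $(\log J)^5=o(m)$.

Exponent three is known, up to factors of $\log n$, when the smallest eigenvalue is bounded below (Chernozhukov, Chetverikov and Koike, 2023). Fang et al. (2023) obtain near root-$n$ rates when every three coordinates are nondegenerate. Where these two results apply, their rate in $n$ is better than ours. Both conditions fail for all-pairs comparisons. It is known that skewness rules out an exponent below three (Fan, Hall and Yao, 2007; Fang and Koike, 2021), and Theorem 2 adapts that mechanism.

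Our proof borrows the randomized Lindeberg interpolation of Deng and Zhang (2020) and Chernozhukov et al. (2022). It also uses the entropy of a selected index, as in Russo and Zou (2016), and integration by parts for Gibbs measures (Talagrand, 2011). The two steps we believe to be new are Lemma S1, which bounds a replacement error by mutual information through log-concavity, and the reflection in Lemma S2.

### 1.4 Outline of the article

Section 2 gives two examples. Sections 3 and 4 define the estimands and estimators. Section 5 states the results, and Section 6 summarizes them. The Supplement contains all proofs.

## 2 Two Stylized Trials

In the first trial, everyone is eligible for all $J$ arms, allocation is equal, and all pairs are compared. The contrasts $1$ versus $2$, $2$ versus $3$, and $3$ versus $1$ sum to zero. The covariance matrix is singular, although no two contrasts are close to collinear.

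In the second trial, one small arm is compared with many larger arms whose eligibility criteria overlap. Most of the variance of each contrast comes from a subgroup mean within the small arm. The subgroups can be arbitrary, so correlations can approach one in complicated patterns.

## 3 Estimands

### 3.1 Randomization procedure

We observe $n$ independent copies of $O=(W,A,Y)$. Here $W$ contains the baseline variables, $A\in\{1,\dots,J\}$ is the assigned arm, and $Y=Y^{(A)}$. The law of $O$, the design and $J$ may all change with $n$.

**Assumption 1 (Randomization).** For a subvector $Z$ of $W$ and every $a$, we have $A\perp(W,Y^{(a)})\mid Z$. The probabilities $\pi_a(Z)=P(A=a\mid Z)$ are known.

### 3.2 Populations and comparisons

A comparison $t=(j,k,c)$ consists of two arms and coefficients $c_j,c_k\in[-1,1]$. Let $E_t=I\{\pi_j(Z)>0,\pi_k(Z)>0\}$ indicate its ECE population. Put $\rho_t=P(E_t=1)>0$, and write $P_t$ for expectation given $E_t=1$. The estimand is
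$$\Delta_t=c_j\theta_j+c_k\theta_k,\qquad \theta_a=P_tY^{(a)}.$$
We suppress the dependence of arm-level quantities on $t$.

Fix a family of $p$ comparisons and set $\ell=\log(ep)$. If the family contains all pairwise differences and all arm means, then $\ell\asymp\log J$.

## 4 Estimation Methods

### 4.1 A common form for the six estimators

Let $n_t=\sum_iE_{ti}$, and let $\mathbb P_t$ average over these $n_t$ individuals. For $a\in\{j,k\}$, put
$$w_a=I(A=a)/\pi_a(Z),\qquad \psi_a(\mu)=w_a\{Y-\mu(W)\}+\mu(W).$$
Each estimator is specified by a base model $\hat\mu_a$ and a set of cells. The post-strata are those of Qian et al. (2024), within which $\pi_j$ and $\pi_k$ are constant.

| Base model | No cells | One cell | Post-strata |
|---|---|---|---|
| $\hat\mu_a=0$ | IPW | SIPW | PS |
| Fitted working model | AIPW | SAIPW | APS |

With cell indicators $s_h$, define
$$\hat\gamma_{ah}=\frac{\mathbb P_t\{w_as_h(Y-\hat\mu_a)\}}{\mathbb P_t(w_as_h)},\qquad \hat\mu_a^\star=\hat\mu_a+\sum_h\hat\gamma_{ah}s_h,\qquad \hat\theta_a=\mathbb P_t\psi_a(\hat\mu_a^\star).$$
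These formulas reproduce the six estimators exactly. Set $\hat\Delta_t=\sum_ac_a\hat\theta_a$.

Let $\mu_a$ be the deterministic limit of the base model. Define $\gamma_{ah}=P_t(Y^{(a)}-\mu_a\mid s_h=1)$ and $\mu_a^\star=\mu_a+\sum_h\gamma_{ah}s_h$. The influence function and its variance are
$$\phi_t=\sum_ac_a\{\psi_a(\mu_a^\star)-\theta_a\},\qquad \sigma_t^2=P_t\phi_t^2 .$$
This is the variance given by Theorem 1 of Qian et al. (2024).

### 4.2 Simultaneous intervals

Let $\hat\phi_t$ be $\phi_t$ with estimates substituted, and let $\hat\sigma_t^2=\mathbb P_t\hat\phi_t^2$. With independent random signs $\epsilon_i$, define
$$T_t=\frac{\sqrt{n_t}\,(\hat\Delta_t-\Delta_t)}{\hat\sigma_t},\qquad T_t^*=\frac{\sum_{i:E_{ti}=1}\epsilon_i\hat\phi_t(O_i)}{\sqrt{n_t}\,\hat\sigma_t}.$$
Let $\hat z$ be the $1-\alpha$ quantile of $\max_t|T_t^*|$ given the data. The intervals are $\hat\Delta_t\pm\hat z\hat\sigma_t/\sqrt{n_t}$.

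## 5 Asymptotic Theory

### 5.1 Simultaneous asymptotic normality

Let $\underline\pi_t$ be the infimum of $\min(\pi_j,\pi_k)$ over the ECE population. Define
$$N_t=n\rho_t\underline\pi_t,\qquad v_t=\underline\pi_t\sigma_t^2,\qquad m=\min_tN_tv_t .$$
Typically $v_t$ is of order one, and $N_t$ is comparable to the size of the smaller arm within the ECE population.

**Assumption 2 (Boundedness).** The outcomes and base models take values in $[-1,1]$, and $\underline\pi_t,\sigma_t>0$. For PS and APS, every post-stratum has $P_t$-probability at least a constant $c_0>0$.

**Assumption 3 (Uniform stability; for fitted working models only).** There are deterministic, pointwise measurable classes $\mathcal F_{ta}\ni\mu_a$ of $[-1,1]$-valued functions with the following property. Put
$$\mathcal J(\delta)=\max_{t,a}\int_0^\delta\sup_Q\{1+\log N(\varepsilon,\mathcal F_{ta},L_2(Q))\}^{1/2}\,d\varepsilon ,$$
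where $N(\cdot)$ is the covering number and $Q$ ranges over finitely supported laws. For some $\delta_n\in[(m\ell)^{-1/4},1]$ satisfying
$$\ell\delta_n+\sqrt\ell\,\mathcal J(\delta_n)=o(\min_t\sqrt{v_t}),$$
we have, with probability tending to one, $\hat\mu_a\in\mathcal F_{ta}$ and $P_t(\hat\mu_a-\mu_a)^2\le\delta_n^2$ for all $t,a$.

For a fixed design, this is the stability and Donsker assumption of Qian et al. (2024) with a bounded envelope. Suppose instead that $v_t\asymp1$, $\ell^3=o(m)$, and the log covering numbers are $O(1/\varepsilon)$. Then it asks only that the largest $L_2$ error be $o_p(1/\ell)$. The parametric rate $\sqrt{\ell/m}$ meets this requirement.

Let $G$ be a centered Gaussian vector with unit variances and the correlation matrix of $(E_t\phi_t)_t$. Define $d\in[0,1]$ by $1-d^2=\max_{t\ne u}|\mathrm{Corr}(G_t,G_u)|$, with $d=1$ if $p=1$.

**Theorem 1.** *Take any one of the six estimators. Suppose that Assumptions 1–3 hold and*
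$$\ell^3\log^2\{e+\min(\ell,1/d)\}=o(m).\tag{1}$$

*(a) The supremum of $|P(T\in R)-P(G\in R)|$ over all closed rectangles $R\subset\mathbb R^p$ tends to zero.*

*(b) The intervals of Section 4.2 cover all the $\Delta_t$ with probability tending to $1-\alpha$.*

The value $d=0$ is allowed. Thus $\ell^3\log^2(e+\ell)=o(m)$ suffices for every design, including the second trial of Section 2.

**Corollary 1 (Comparable allocation).** *Let the family consist of differences $\theta_j-\theta_k$ for distinct unordered pairs. Suppose there is a constant $c_1>0$ such that, on each ECE population and for both arms $a$,*
$$\mathrm{Var}(Y^{(a)}\mid W)\ge c_1,\qquad \pi_a(Z)\le\underline\pi_t/c_1 .$$
*Under Assumptions 1–3, we have $m\asymp\min_tN_t$, and Theorem 1 holds whenever $\ell^3=o(m)$. If all comparisons share one control, the two conditions are needed only for the experimental arms.*

**Corollary 2 (Unbounded outcomes).** *For IPW, SIPW and PS, remove the bound on the outcomes from Assumption 2. For a sequence $\tau_n$, put $e_t=\max_aP_t\{(Y^{(a)})^2I(|Y^{(a)}|>\tau_n)\}/v_t$. Theorem 1 holds with (1) replaced by*
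$$nP(|Y|>\tau_n)\to0,\qquad \max_te_t\Big(\ell^2+\frac{\sqrt{\ell N_tv_t}}{\tau_n}\Big)\to0,\qquad \tau_n^2\ell^3\log^2(e+\ell)=o(m).$$

For a fixed law and design, Corollary 2 needs only finite second moments: take $\tau_n/\sqrt n\to0$ slowly enough.

### 5.2 Sharpness

**Theorem 2.** *Let everyone be eligible for all $J$ arms, with equal allocation, and put $N=n/J$. Let $Y^{(1)}=0$ and $Y^{(j)}\sim\mathrm{Bernoulli}(\theta)$ for $j\ge2$, where $\theta\in(0,1/2)$. Compare every arm with arm 1 using SIPW. Let $z$ be the $1-\alpha$ quantile of $\max_t|G_t|$. If $J\to\infty$ and $\ell^3/N\to c\in(0,\infty)$, then*
$$\limsup_nP(\max_t|T_t|\le z)\le(1-\alpha)^{\cosh(\kappa\sqrt{8c}/3)}<1-\alpha,\qquad \kappa=\frac{1-2\theta}{\sqrt{\theta(1-\theta)}}.$$

This trial satisfies the shared-control conditions of Corollary 1, and $m=N\theta(1-\theta)$. Hence $\ell^3=o(m)$ cannot be relaxed to $\ell^3\le\varepsilon m$ for any fixed $\varepsilon>0$.

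### 5.3 A central limit theorem for arbitrary covariance

The following result drives Theorem 1. Its constant $C$ is universal.

**Theorem 3.** *Let $D_1,\dots,D_n$ be independent centered vectors in $\mathbb R^p$ with $\|D_i\|_\infty\le b$. Let $U=\sum_iD_i$, and let $G$ be centered Gaussian with the covariance of $U$. For $d\in[0,1]$, put*
$$\Lambda=\log\{e+1/\max(d,b\sqrt\ell)\}.$$

*(a) If $\mathrm{Var}(U_t)\le1$ for all $t$, and $\mathrm{Var}(U_t-U_u)\ge d^2$ for all $t\ne u$, then for every $a\in\mathbb R^p$,*
$$\big|E\max_t(a_t+U_t)-E\max_t(a_t+G_t)\big|\le Cb\ell\Lambda .$$

*(b) If $\mathrm{Var}(U_t)=1$ for all $t$, and $|\mathrm{Corr}(U_t,U_u)|\le1-d^2$ for all $t\ne u$, then*
$$\sup_R|P(U\in R)-P(G\in R)|\le C(b^2\ell^3\Lambda^2)^{1/4}.$$

Take $b\asymp n^{-1/2}$ and $d=0$. Part (b) then gives the central limit theorem whenever $(\log p)^3(\log\log p)^2=o(n)$. For bounded vectors, this establishes the conjectured exponent three with no condition on the correlations.

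## 6 Summary and Recommendations

The six ECE estimators can be used jointly across a large master protocol, with a critical value computed from their estimated influence functions. The size of the smallest arm should be large relative to $(\log J)^3$. At that boundary, skewed outcomes can cause undercoverage even in the simplest design.

Three points remain open. For nearly collinear comparisons, our sufficient and necessary conditions differ by $(\log\log J)^2$. For unbounded outcomes, we have only the sufficient condition of Corollary 2. Finally, we do not claim that the power $1/4$ in Theorem 3(b) is optimal.

## Supplement: Technical Proofs

Constants $C$ and $c$ may change from line to line. They are universal in Sections S1–S4 and may depend on $c_0,c_1$ afterwards.

### S1 Standard facts

**(F1)** Suppose independent centered vectors in $\mathbb R^p$ have sup norm at most $b$, and each coordinate of their sum has variance at most $v$. Then the sum has expected sup norm at most $C(\sqrt{v\ell}+b\ell)$. This follows from Bernstein's inequality.

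**(F2)** If $G$ is centered Gaussian with unit variances, then $P\{x<\max_t(a_t+G_t)\le x+\varepsilon\}\le C\varepsilon\sqrt\ell$ for all $a$ and $x$. This is Nazarov's inequality (Chernozhukov et al., 2017, Lemma A.1).

**(F3)** Integrating a log-concave function over some of its arguments gives a log-concave function (Prékopa, 1973).

**(F4)** For probability vectors, $\|\sqrt q-\sqrt{q'}\|_2^2\le\mathrm{KL}(q\|q')$. If the $\omega_i$ are independent and $t^*$ is discrete, mutual information and entropy satisfy $\sum_i\mathsf I(\omega_i;t^*)\le\mathsf H(t^*)$. Also, $\mathsf H(t^*)\le-E\log g_{t^*}$ for any probability vector $g$. See Cover and Thomas (2006).

**(F5)** Let a pointwise measurable class have envelope $F$, uniform entropy integral at most $\mathcal J$, and second moments at most $\delta^2PF^2$. For $n$ observations, with probability at least $1-e^{-x}$,
$$\sup_f|(\mathbb P-P)f|\le C\Big[\{\mathcal J(\delta)+\delta\sqrt x\}\sqrt{PF^2/n}+\{\mathcal J(\delta)^2/\delta^2+x\}\|F\|_\infty/n\Big].$$
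This combines Theorem 5.2 of Chernozhukov, Chetverikov and Kato (2014) with Talagrand's concentration inequality.

### S2 Replacing one multiplier

Let $\omega$ be uniform on the disc of radius $2$ in $\mathbb R^2$. Let $\zeta$ be uniform on the vertices $y_1,y_2,y_3$ of an equilateral triangle centered at zero, with $|y_l|=\sqrt2$. Both have mean zero and identity covariance.

**Lemma S1.** *For $u\in\mathbb R^2$, let $q(u)$ be a probability vector whose coordinates $q_t$ are log-concave in $u$. Put*
$$\bar q=Eq(\omega),\qquad h(u)=\|\sqrt{q(u)}-\sqrt{\bar q}\|_2^2,\qquad \bar h=Eh(\omega).$$
*Suppose that, for vectors $x_t\in\mathbb R^2$ with $|x_t|\le2b$,*
$$f(u)=f(0)+\int_0^1\sum_t(x_t\cdot u)\,q_t(\lambda u)\,d\lambda .$$
*Then $|Ef(\zeta)-Ef(\omega)|\le Cb\bar h$.*

**Proof.** For $x,y\ge0$ and $0<\lambda<1$,
$$(1-\lambda)x+\lambda y-x^{1-\lambda}y^\lambda\le(\sqrt x-\sqrt y)^2 .$$
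To see this, add the nonnegative expression obtained by exchanging $\lambda$ and $1-\lambda$. Then use $x^{1-\lambda}y^\lambda+x^\lambda y^{1-\lambda}\ge2\sqrt{xy}$.

Let $u=(1-\lambda)u_0+\lambda u_1$ and $\tilde q=(1-\lambda)q(u_0)+\lambda q(u_1)$. Log-concavity gives
$$\tilde q_t-q_t(u)\le\{\sqrt{q_t(u_0)}-\sqrt{q_t(u_1)}\}^2.$$
The left sides sum to zero, so their absolute values sum to twice their positive parts. Hence
$$\|q(u)-\tilde q\|_1\le4\{h(u_0)+h(u_1)\}.\tag{S1}$$
Squared Hellinger distance is convex and is bounded by the $L_1$ distance. Therefore
$$h(u)\le2\|q(u)-\tilde q\|_1+2\|\sqrt{\tilde q}-\sqrt{\bar q}\|_2^2\le10\{h(u_0)+h(u_1)\}.\tag{S2}$$

If $|u|\le\sqrt2$, apply (S2) to the endpoints $u\pm\omega/4$. Each has density at most $16$ times that of $\omega$. Averaging gives $h(u)\le320\bar h$.

Let $L$ be the affine map that agrees with $q$ at $y_1,y_2,y_3$. Apply (S1) along an edge, and then along segments from the opposite vertex. This gives $\|q-L\|_1\le C\bar h$ throughout the triangle.

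For $|u|\le2$, the point $u/4$ lies in the triangle. By (S1),
$$\|q(u)-4q(u/4)+3q(0)\|_1\le16\{h(0)+h(u)\}.$$
Since $L(u)=4L(u/4)-3L(0)$, we obtain $\|q(u)-L(u)\|_1\le C\{\bar h+h(u)\}$. Apply this at $\lambda u$ and use (S2) to get
$$\sup_{0\le\lambda\le1}\|q(\lambda u)-L(\lambda u)\|_1\le C\{\bar h+h(u)\}.$$

Replacing $q$ by $L$ in the formula for $f$ gives a polynomial of degree at most two. It differs from $f(u)$ by at most $Cb\{\bar h+h(u)\}$. The polynomial has the same mean under $\zeta$ and $\omega$, and $Eh(\zeta)+Eh(\omega)\le C\bar h$. ∎

### S3 The reflection step

Write $F(x)=\max_t(a_t+x_t)$.

**Lemma S2.** *Under the conditions of Theorem 3(a), let $D_{i1},D_{i2},D_{i3}$ be independent copies of $D_i$, independent across $i$. Then*
$$\Big|EF(U)-EF\Big(\sum_i\frac{2D_{i1}+2D_{i2}-D_{i3}}3\Big)\Big|\le Cb\ell\Lambda .$$

**Proof.** The case $p=1$ is trivial, so let $p\ge2$.

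*Step 1: interpolation.* Put $\bar D_i=\frac13\sum_lD_{il}$ and $V_i=\frac13\sum_lD_{il}y_l^\top$. Then $V_iy_l=D_{il}-\bar D_i$, and the rows of $V_i$ have norm at most $\sqrt2b$. Also, $EV_iV_i^\top=\frac23\mathrm{Cov}(D_i)$.

Take independent copies $\zeta_i,\omega_i$ of $\zeta,\omega$. The vector $\bar D_i+V_i\zeta_i$ has the law of $D_i$. Its reflection $\bar D_i-V_i\zeta_i$ has the law of $(2D_{i1}+2D_{i2}-D_{i3})/3$.

Let the random set $K$ contain each index independently with probability $s$. Define
$$U^0=\sum_i\bar D_i+\sum_{i\notin K}V_i\zeta_i,\qquad U^1=\sum_{i\in K}V_i\omega_i,\qquad \Psi(s)=EF(U^0+U^1).$$
It suffices to prove $|\Psi(1)-\Psi(0)|\le Cb\ell\Lambda$. Indeed, the same argument applies with $-\zeta_i$ in place of $\zeta_i$, and that change leaves $\Psi(1)$ unaltered.

*Step 2: the derivative is bounded by an entropy.* Let $t(x)$ be the smallest index attaining $F(x)$. The sets $\{x:t(x)=t\}$ are convex and partition $\mathbb R^p$. Since $F$ is piecewise linear along lines,
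$$F(x+y)-F(x)=\int_0^1y_{t(x+\lambda y)}\,d\lambda .\tag{S3}$$

Put $t^*=t(U^0+U^1)$. Let $\mathcal G$ be generated by the triples, $K$, and $(\zeta_i)_{i\notin K}$, and condition on $\mathcal G$. For $i\in K$, set $\omega_i=u$ and integrate over the other $\omega$'s. Let $f_i(u)$ be the resulting mean of $F(U^0+U^1)$, and let $q_i(u)$ be the resulting law of $t^*$.

The coordinates of $q_i$ are log-concave by (F3). By (S3), $f_i$ has the form required in Lemma S1, with $x_t$ the rows of $V_i$. That lemma and (F4), both applied conditionally, give
$$\sum_{i\in K}|Ef_i(\omega)-Ef_i(\zeta)|\le Cb\sum_{i\in K}\mathsf I(\omega_i;t^*)\le Cb\,\mathsf H(t^*).$$
Differentiating the product law of $K$ gives $\Psi'(s)=s^{-1}E\sum_{i\in K}\{f_i(\omega)-f_i(\zeta)\}$. Write $H(s)$ for the conditional entropy of $t^*$ given $\mathcal G$, averaged over $\mathcal G$. Then
$$|\Psi'(s)|\le CbH(s)/s,\qquad H(s)\le\ell .\tag{S4}$$

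*Step 3: arbitrary covariance.* Put $s_0=\min(1,b^2\ell)$. Applying (F1) to $\sum_{i\in K}V_i(\omega_i-\zeta_i)$ gives
$$|\Psi(s_0)-\Psi(0)|\le C(\sqrt{s_0\ell}+b\ell)\le Cb\ell .$$
This finishes the proof if $s_0=1$. Otherwise, (S4) yields
$$|\Psi(1)-\Psi(0)|\le Cb\ell\{1+\log(1/s_0)\}.$$
If $d^2<b\sqrt\ell$, then $\log(1/s_0)\le4\Lambda$, and again we are done.

*Step 4: separated coordinates.* It remains to treat $s_0<1$ and $d^2\ge b\sqrt\ell$. In this case $\Lambda=\log(e+1/d)$. For $s\ge s_0$, put $\beta=\sqrt\ell/(ds^{1/4})$, so that $\beta b\le1$. Define the probability vector $g(x)$ by $g_t(x)\propto\exp\{\beta(a_t+x_t)\}$.

Write $U^0=\sum_iD_i^0$. The summands are independent, centered and bounded by $3b$. Moreover, $\mathrm{Cov}(U^0)=(1-2s/3)\mathrm{Cov}(U)$.

Fix $i$, and let $g^\lambda=g\{U^0-(1-\lambda)D_i^0\}$. Differentiation in $\lambda$ gives
$$g^1\cdot D_i^0=g^0\cdot D_i^0+\frac\beta2\int_0^1\sum_{t,u}g_t^\lambda g_u^\lambda(D_{it}^0-D_{iu}^0)^2\,d\lambda .$$
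The vector $g^0$ is independent of $D_i^0$, so the first term on the right has mean zero. Since $\beta b\le1$, all the $g^\lambda$ agree coordinatewise up to a constant factor. Replace $g^\lambda$ by $g^0$, factor the expectation, and then replace $g^0$ by $g^1=g(U^0)$. This yields
$$E\{g(U^0)\cdot D_i^0\}\ge c\beta\sum_{t,u}E\{g_t(U^0)g_u(U^0)\}\,\mathrm{Var}(D_{it}^0-D_{iu}^0).$$

Sum over $i$. The left side is at most $E\|U^0\|_\infty\le C\sqrt\ell$. With $g_{\max}=\max_tg_t(U^0)$, we obtain
$$E(1-g_{\max})\le E\sum_{t\ne u}g_t(U^0)g_u(U^0)\le\frac{C\sqrt\ell}{\beta d^2}=\frac{Cs^{1/4}}d .$$

Convexity of $-\log$ on $[1/p,1]$ gives $-\log g_{\max}\le2\ell(1-g_{\max})$. Because $t^*$ maximizes $a+U^0+U^1$,
$$-\log g_{t^*}(U^0)\le-\log g_{\max}+2\beta\|U^1\|_\infty .$$
By (F1), $E\|U^1\|_\infty\le C\sqrt{s\ell}$ for $s\ge s_0$. Since $g(U^0)$ is $\mathcal G$-measurable, (F4) now gives $H(s)\le C\ell s^{1/4}/d$. Finally, (S4) implies
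$$|\Psi(1)-\Psi(s_0)|\le Cb\ell\int_0^1\min(1,s^{1/4}/d)\,\frac{ds}s\le Cb\ell\Lambda .\qquad∎$$

### S4 Proof of Theorem 3

(a) The vectors $2D_{i1}/3$, $2D_{i2}/3$ and $-D_{i3}/3$ form a new independent centered array. Their sum has the covariance of $U$, and their sup norms are at most $2b/3$.

Apply Lemma S2 repeatedly. The total error is at most
$$Cb\ell\sum_{r\ge0}(2/3)^r(\Lambda+r)\le Cb\ell\Lambda .$$
With $n$ and $p$ fixed, the successive sums converge in law to $G$ by Lindeberg's theorem. Their second moments are constant and $F$ is Lipschitz, so the expectations of $F$ converge as well.

(b) Let $R=\prod_t[l_t,u_t]$ be a nonempty rectangle other than $\mathbb R^p$. Put $M(x)=\max_t\max(x_t-u_t,\,l_t-x_t)$, omitting infinite endpoints. Then $x\in R$ exactly when $M(x)\le0$.

Apply (a) to the relevant coordinates of $(U,-U,0)$, whose differences have variance at least $d^2$. For every real $x$,
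$$|E\max\{M(U),x\}-E\max\{M(G),x\}|\le\eta:=Cb\ell\Lambda .$$
For any integrable $M$,
$$E\max(M,\varepsilon)-E\max(M,0)=\int_0^\varepsilon P(M\le x)\,dx .$$
Together with (F2), this gives
$$P(U\in R)\le P(G\in R)+C\varepsilon\sqrt\ell+2\eta/\varepsilon .$$
Integrating over $[-\varepsilon,0]$ gives the matching lower bound. Take $\varepsilon^2=\eta/\sqrt\ell$. ∎

### S5 Proof of Theorem 1

All stochastic orders below hold uniformly over comparisons, arms and cells. Assumption 2 gives $|\phi_t|\le C/\underline\pi_t$ and $v_t\le C$, so $N_t\ge cm$. Define
$$D_{it}=\frac{E_{ti}\phi_t(O_i)}{\sigma_t\sqrt{n\rho_t}},\qquad U=\sum_iD_i .$$
The summands are centered and bounded by $b=C/\sqrt m$, and $U$ has the covariance of $G$.

With $y=m/\ell^3\to\infty$, we have $\Lambda\le\log\{e+\min(\ell,1/d)\}+\log y$ for large $n$. Hence (1) implies $b^2\ell^3\Lambda^2\to0$, and Theorem 3(b) applies to $U$. We next show that $T$ is close to $U$.

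*Step 1: fixed functions.* Bernstein's inequality gives
$$\frac{n_t}{n\rho_t}=1+O_p(\sqrt{\ell/m}),\qquad \sum_iD_{it}^2=1+O_p(\sqrt{\ell/m}),\qquad \|U\|_\infty=O_p(\sqrt\ell).$$
Note that $\sqrt{\ell/m}=o(1/\ell)$.

Take any bounded number of fixed, uniformly bounded functions $f$ for each comparison. Then $(\mathbb P_t-P_t)f$ and $(\mathbb P_t-P_t)(w_af)$ are both
$$O_p(\sqrt{\ell/N_t})=o_p(\sqrt{v_t}/\ell).\tag{S5}$$

*Step 2: fitted models.* Let $r_a=\hat\mu_a-\mu_a$. We claim that
$$\mathbb P_t\{(w_a-1)r_a\}=o_p\big(\sqrt{v_t/(N_t\ell)}\big),\qquad \mathbb P_t\{(1+w_a)r_a^2\}=o_p(v_t/\ell^2).\tag{S6}$$
There is nothing to prove when the base model is zero.

Otherwise, condition on $n_t$. Consider the functions $(w_a-1)r$ and $(1+w_a)r^2$, where $r\in\mathcal F_{ta}-\mu_a$ and $P_tr^2\le\delta_n^2$. They have envelope $F=4(w_a+\underline\pi_t^{-1/2})$, which satisfies $P_tF^2\asymp1/\underline\pi_t$ and $\|F\|_\infty\le8/\underline\pi_t$. Their second moments are at most $\delta_n^2P_tF^2$. Both maps are pointwise $F$-Lipschitz in $r$, so their entropy integrals are at most $C\mathcal J$.

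By (F5) and a union bound, the centered empirical averages are uniformly
$$O_p\Big(\frac{\mathcal J(\delta_n)+\delta_n\sqrt\ell}{\sqrt{N_t}}+\frac{\mathcal J(\delta_n)^2/\delta_n^2+\ell}{N_t}\Big).$$
Divide this rate by $\sqrt{v_t/(N_t\ell)}$ and use $\delta_n^2\ge(m\ell)^{-1/2}$. The result is at most
$$\frac{\sqrt\ell\,\mathcal J(\delta_n)+\ell\delta_n}{\sqrt{v_t}}+\ell\mathcal J(\delta_n)^2+\sqrt{\ell^3/m}\longrightarrow0 .$$
The population means are zero and at most $2\delta_n^2$, respectively. Also, $\sqrt{v_t/(N_t\ell)}\le v_t/\sqrt{m\ell}=o(v_t/\ell^2)$. This proves (S6).

*Step 3: linearization.* We have
$$\hat\gamma_{ah}-\gamma_{ah}=\frac{\mathbb P_t\{w_as_h(Y-\mu_a-\gamma_{ah}-r_a)\}}{\mathbb P_t(w_as_h)}=o_p(\sqrt{v_t}/\ell).$$
Here we used (S5), (S6), the Cauchy–Schwarz inequality, and the lower bound on the cell probabilities. It follows that
$$\hat\theta_a-\mathbb P_t\psi_a(\mu_a^\star)=-\mathbb P_t\{(w_a-1)r_a\}-\sum_h(\hat\gamma_{ah}-\gamma_{ah})\,\mathbb P_t\{(w_a-1)s_h\}$$
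is $o_p(\sqrt{v_t/(N_t\ell)})$. Since $\sqrt{v_t/N_t}=\sigma_t/\sqrt{n\rho_t}$, Step 1 gives
$$\sqrt{n_t}\,(\hat\Delta_t-\Delta_t)/\sigma_t=U_t+o_p(\ell^{-1/2}).$$

*Step 4: studentization.* We have $(w_a-1)^2\le(1+w_a)/\underline\pi_t$ and $\hat\theta_a-\theta_a=o_p(\sqrt{v_t}/\ell)$. Steps 2 and 3 therefore give
$$\mathbb P_t(\hat\phi_t-\phi_t)^2=o_p(\sigma_t^2/\ell^2).\tag{S7}$$
With Step 1, this yields $\hat\sigma_t/\sigma_t=1+o_p(1/\ell)$. Hence $\|T-U\|_\infty=o_p(\ell^{-1/2})$. Part (a) follows from Theorem 3(b) and (F2) by enlarging and shrinking rectangles.

*Step 5: the bootstrap.* Let $U^*=\sum_i\epsilon_iD_i$, and write $P^*$ for probability given the data. By (S7) and Step 1, the coefficients of $(\epsilon_i)_i$ in $T_t^*$ and $U_t^*$ differ by $o_p(1/\ell)$ in Euclidean norm. Hoeffding's inequality gives $\|T^*-U^*\|_\infty=o_p(\ell^{-1/2})$.

We now use the two-copy argument of Hoeffding (1952). Apply Theorem 3(b) to the vectors $\epsilon_iD_i$, and also to $(\epsilon_iD_i,\epsilon_i'D_i)$ with independent signs $\epsilon_i'$. The second sum has block diagonal covariance, so the same $d$ applies. Uniformly in $R$,
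$$EP^*(U^*\in R)=P(G\in R)+o(1),\qquad E\{P^*(U^*\in R)^2\}=P(G\in R)^2+o(1).$$
Together with (F2), this shows $\sup_RE|P^*(T^*\in R)-P(G\in R)|\to0$.

Thus, for every small $\varepsilon>0$, the value $\hat z$ lies between the $1-\alpha-\varepsilon$ and $1-\alpha+\varepsilon$ quantiles of $\|G\|_\infty$ with probability tending to one. Part (a) now implies part (b). ∎

### S6 Proofs of Corollaries 1 and 2

*Corollary 1.* For $t\ne u$, choose an arm $a$ that belongs to $t$ but not to $u$. With a shared control, this is the experimental arm. Put $\eta=E_tc_aw_a\{Y-E(Y\mid W,A)\}$.

On the event $A=a$, the variable $E_u\phi_u$ is a function of $W$. It is therefore orthogonal to $\eta$. On the other hand,
$$E(\eta E_t\phi_t)=E\eta^2=\rho_tP_t\{\mathrm{Var}(Y^{(a)}\mid W)/\pi_a\}\ge c_1^2\rho_t/\underline\pi_t .$$
Thus $c_1^2\le v_t\le C$. Bessel's inequality gives $\mathrm{Corr}(G_t,G_u)^2\le1-c_1^2/C$, so $d$ is bounded away from zero. ∎

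*Corollary 2.* Replace each potential outcome by $Y^{(a)}I(|Y^{(a)}|\le\tau_n)$. With probability tending to one, the data do not change.

The estimand changes by at most $Ce_tv_t/\tau_n=o(\sqrt{v_t/(N_t\ell)})$. The influence function changes in $L_2(P_t)$ by at most $C\sigma_t\sqrt{e_t}=o(\sigma_t/\ell)$. The two Gaussian vectors can therefore be coupled within $o_p(\ell^{-1/2})$ in sup norm.

After division by $\tau_n$, the truncated outcomes satisfy the conditions of Theorem 1, with effective size $\{1+o(1)\}m/\tau_n^2$. Its proof also shows that the change of estimand moves $T$ by $o_p(\ell^{-1/2})$. Both perturbations are negligible by (F2). ∎

### S7 Proof of Theorem 2

The coordinates of $G$ are independent. Hence
$$2p\{1-\Phi(z)\}\to-\log(1-\alpha),\qquad z^2\sim2\ell,\qquad z^3/\sqrt N\to\sqrt{8c}.$$

The control arm is nonempty with probability tending to one. On that event, let $\nu_j$ and $\bar Y_j$ be the size and mean outcome of arm $j$. Then
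$$T_j=\frac N{\nu_j}\cdot\frac{x_j}{(1+\kappa x_j/\sqrt{\nu_j}-x_j^2/\nu_j)^{1/2}},\qquad x_j=\frac{\sqrt{\nu_j}\,(\bar Y_j-\theta)}{\sqrt{\theta(1-\theta)}} .$$
Given the assignments, these statistics are independent, and each is increasing in $x_j$.

Call arm $j$ typical if $|\nu_j-N|\le N^{1/2}\ell^{1/4}$. By the Chebyshev and Markov inequalities, a fraction $1-o_p(1)$ of the arms are typical. Uniformly over typical arms, the event $\pm T_j>z$ is the event
$$\pm x_j>z\pm\frac{\kappa z^2}{2\sqrt N}+o(1/z).$$

Cramér's theorem (Petrov, 1975, Chapter VIII) states that, uniformly for $0\le x=O(\nu_j^{1/6})$,
$$P(\pm x_j>x\mid\nu_j)=\{1-\Phi(x)\}\exp\Big(\pm\frac{\kappa x^3}{6\sqrt{\nu_j}}\Big)\{1+o(1)\}.$$
Shifting the threshold multiplies the normal tail by $\exp\{\mp\kappa z^3/(2\sqrt N)+o(1)\}$. Adding the two tails gives
$$P(|T_j|>z\mid\nu_j)=2\{1-\Phi(z)\}\{\cosh(\kappa\sqrt{8c}/3)+o(1)\}.$$
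Multiply the complementary probabilities over the typical arms and take expectations. ∎
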